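\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{setup}[theorem]{Setup}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cb}{\overline{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{A gap theorem for Galois conjugates of motivic local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Kronecker's argument, a motivic local system with infinite monodromy has a non-unitary Galois conjugate. We show that a definite proportion of its conjugates are non-unitary, and that their mean Hodge degree is comparable to the largest one. The constants depend only on the rank and on the gonality of the base curve, and the dependence on the gonality is optimal. We deduce that Shimura varieties with mostly compact archimedean factors are hyperbolic at every level. We also obtain a density form of the $p$-curvature conjecture for Picard--Fuchs equations of order two.
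\end{abstract}

\maketitle

\section{Introduction}\label{section:introduction}
The following form of Kronecker's theorem enters into Katz's proof of the $p$-curvature conjecture for Gauss--Manin connections, see \cite[\S4.2]{Kat72}.

\begin{theorem}\label{theorem:kronecker}
Let $E$ be a number field and let $\LL$ be an $E$-local system on a connected manifold, whose monodromy preserves an $\mathcal O_E$-lattice. If $\LL_\sigma:=\LL\otimes_{E,\sigma}\CC$ is unitary for every $\sigma\colon E\hookrightarrow\CC$, then $\LL$ has finite monodromy.
\end{theorem}

Indeed, the monodromy group is then both discrete and bounded. For an arbitrary local system, no embedding can be left out. This article is about how many can be left out when $\LL$ comes from geometry.

\begin{setup}\label{setup}
Let $C$ be a smooth connected complex algebraic curve. Let $\gamma$ be the gonality of its smooth compactification $\Cb$. Let $E$ be a number field of degree $d$ and let $\LL$ be an $E$-local system of rank at most $r$ on $C$. We suppose that
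\begin{enumerate}
\item $\LL$ is \emph{integral}, i.e., its monodromy preserves an $\mathcal O_E$-lattice; and
\item each $\LL_\sigma$ is endowed with a polarized complex variation of Hodge structure.
\end{enumerate}
Let $\nu(\LL)$ be the proportion of the $d$ embeddings $\sigma$ for which $\LL_\sigma$ is not unitary. Let $\theta_\sigma$ be the Higgs field of $\LL_\sigma$, and define the \emph{Hodge degree}
\[\deg\LL_\sigma:=\frac{i}{2\pi}\int_C\tr(\theta_\sigma\wedge\theta_\sigma^*).\]
\end{setup}

The integrand is the Chern form of the Griffiths line bundle $\bigotimes_p\det\mathrm{Fil}^p$. In weight one, the Hodge degree is the parabolic degree of the Hodge bundle.

Call a complex local system \emph{motivic} if, on a dense Zariski open subset, it is a subquotient of $R^if_*\CC$ for a smooth projective morphism $f$. By \cite[Proposition 1.13]{Del87}, the restriction of a motivic local system to such a subset is one of the $\LL_\sigma$, for some $\LL$ satisfying (1) and (2).

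\begin{question}\label{question}
In Setup \ref{setup}, suppose that $\LL$ has infinite monodromy. How small can $\nu(\LL)$ be? For instance, are there Picard--Fuchs equations of order two on $\PP^1$, with any number of singular points, for which it is arbitrarily small?
\end{question}

Our main result compares the Hodge degrees of the conjugates.

\begin{theorem}\label{theorem:main}
For every $r$ there is a constant $0<c(r)<1$ such that, in Setup \ref{setup},
\[\frac1d\sum_\sigma\sqrt{\deg\LL_\sigma}\ \geq\ \frac{c(r)}{\log 2\gamma}\,\max_\sigma\sqrt{\deg\LL_\sigma}.\]
Moreover, if $\LL$ has infinite monodromy, then
\[\nu(\LL)\ \geq\ \frac{c(r)}{\log 2\gamma}.\]
\end{theorem}

The constant does not depend on the field $E$, the genus, the number or position of the punctures, or the local monodromies. The same $c(r)$ is used in all statements below.

\begin{remark}\label{remark:sharp}
For $r\geq2$, the factor $\log2\gamma$ cannot be replaced in either inequality by a function that is $o(\log\gamma)$. Nor can $c(r)$ be chosen independently of $r$, even for $\gamma=1$. Examples are given in Appendix \ref{section:examples}.
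\end{remark}

We give three applications. The first is to Shimura varieties. We stress that the group $\Gamma$ below may have torsion, and that $Y$ is the coarse quotient.

\begin{corollary}\label{corollary:shimura}
Let $F$ be a totally real field of degree $d$, and let $G$ be an absolutely simple adjoint $F$-group of dimension $r$. Suppose that $G$ is non-compact of Hermitian type at $s\geq1$ real places and compact at the others. Let $\mathcal D$ be the associated Hermitian symmetric domain, let $\Gamma\subset G(F)\cap G(F\otimes\mathbb R)^+$ be any arithmetic subgroup, and set $Y=\Gamma\backslash\mathcal D$.
\begin{enumerate}
\item Every algebraic curve with a non-constant morphism to $Y$ has gonality at least $\frac12\exp(c(r)\,d/s)$.
\item If $s/d<c(r)$, then $Y$ is Kobayashi hyperbolic.
\end{enumerate}
\end{corollary}

The second application is to Grothendieck's $p$-curvature conjecture. A \emph{Picard--Fuchs equation} is a connection which, on a dense open subset, is a subquotient of the Gauss--Manin connection of a smooth projective family.

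\begin{corollary}\label{corollary:pcurvature}
Let $C$ be a smooth geometrically connected curve over a number field $k\subset\CC$, of geometric gonality $\gamma$. Let $M$ be a connection of rank $r$ on $C$ with infinite monodromy. Suppose that
\begin{enumerate}
\item $M_\CC$ is a subquotient of $\mathcal H^1_{\rm dR}(A/C_\CC)$ for an abelian scheme $A$; or
\item $r=2$ and $M_\CC$ is a Picard--Fuchs equation.
\end{enumerate}
Then the primes $p$ such that $M$ has non-zero $p$-curvature at some place above $p$ form a set of lower density at least $c(r)/\log2\gamma$.
\end{corollary}

Thus there is an absolute constant $\epsilon>0$ with the following property. If a Picard--Fuchs equation of order two over $\QQ(x)$ has vanishing $p$-curvature for a set of primes of density greater than $1-\epsilon$, then all its solutions are algebraic. The theorems of Katz \cite{Kat72} and Andr\'e \cite{And04} ask for vanishing at almost all primes. Katz's argument by itself only yields a threshold that tends to $1$ with the degree of the coefficient field.

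The third application is to bases of higher dimension. It covers, for instance, complements of arbitrary hypersurfaces in $\PP^n$.

\begin{corollary}\label{corollary:higher}
Let $X/\CC$ be a smooth projective variety which is rationally connected or abelian. Let $U\subset X$ be a dense Zariski open subset. Let $\LL$ be an $E$-local system of rank $r$ on $U$ which satisfies conditions (1) and (2) of Setup \ref{setup} and has infinite monodromy. Then $\nu(\LL)\geq c(r)$.
\end{corollary}

Question \ref{question} was suggested by the work of Krishnamoorthy--Yang--Zuo \cite{KYZ}, which is guided by the problem of recognizing motivic local systems from Hodge-theoretic and crystalline data. They use the periodic Higgs--de Rham flows of Lan--Sheng--Zuo \cite{LSZ19}. For an abelian scheme with multiplication by $E$, Frobenius permutes the Higgs bundles of the $\LL_\sigma$, and these are the terms of the flows. Theorem \ref{theorem:main} says that a definite proportion of the terms have non-zero Higgs field, however long the periods are.

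We do not solve the recognition problem. In particular, we leave open the question of Simpson recorded in \cite[\S1]{KYZ}: is a local system on a smooth projective variety of dimension at least two motivic if its restriction to a smooth ample divisor is? Such a local system satisfies (1) and (2) by \cite[Corollary 4.3]{Sim92}. So Theorem \ref{theorem:main} holds for it along every curve.

Earlier results in the direction of Question \ref{question} concern Fuchsian groups. Long--Maclachlan--Reid \cite{LMR06} bound the degree of the trace field of an arithmetic Fuchsian group of genus zero. They use the spectral gap for congruence subgroups, as does Abramovich's bound for the gonality of modular curves \cite{Abr96}. Nugent--Voight \cite{NV17} show that only finitely many triangle groups have a given number of non-unitary conjugates. Belolipetsky--Cosac--D\'oria--Teixeira Paula \cite{BCDT} prove finiteness for semi-arithmetic groups when this number, the coarea and the stretch are all bounded. Their tool is the arithmetic Margulis lemma, which Fr\k{a}czyk--Hurtado--Raimbault \cite{FHR} derived from Breuillard's height gap theorem \cite{Bre11}. Breuillard's theorem is also our arithmetic input. In our setting the individual conjugates need not have discrete monodromy, and neither the area nor the number of non-unitary conjugates is bounded.

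Hyperbolicity and gonality bounds at high level are due to Nadel \cite{Nad89}, Hwang--To \cite{HT06} and Brunebarbe \cite{Bru20}, among others. In Corollary \ref{corollary:shimura}, the ratio $d/s$ takes the place of the level. Another recent result that depends on the base only through its gonality is the torsion bound of Looper--Yap \cite{LY26} for abelian varieties of fixed dimension.

Here is an outline of the proof of Theorem \ref{theorem:main}. We measure lengths on $C$ with the average of the Hodge metrics of all the conjugates.
\begin{enumerate}
\item[\textbf{Step 1}] In Section \ref{section:margulis}, we deduce from Breuillard's theorem that loops of length at most $\ell(r)$ generate a virtually solvable monodromy group.
\item[\textbf{Step 2}] In Section \ref{section:hardy}, we treat one variation of Hodge structure with virtually solvable monodromy. We show that its Hodge degree, weighted by $\psi^2$, is bounded by the Dirichlet energy of the test function $\psi$.
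\item[\textbf{Step 3}] In Section \ref{section:partition}, we construct a partition of unity with supports of bounded diameter, for an arbitrary conformal metric on $\Cb$. Its energy is at most a constant times $\log^2 2\gamma$ times the area. No bound on curvature or injectivity radius is needed. This is why the punctures play no role.
\item[\textbf{Step 4}] In Section \ref{section:proof}, we apply Step 2 to a single conjugate and to each function from Step 3, and we sum.
\end{enumerate}
The corollaries are proved in Section \ref{section:applications}. Appendix \ref{section:ranktwo} recalls why local systems of rank two come from abelian schemes.

\section{Notation}\label{section:notation}
We use the following notation from now on.
\begin{itemize}
\item A \emph{density} $\mu$ on a Riemann surface is given in each holomorphic coordinate $z=x+iy$ by $m(z)|dz|$ with $m\geq0$.
\begin{itemize}
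\item The $\mu$-length of a path is the integral of $\mu$ along it.
\item If $\mu$ is continuous and positive, then $d_\mu$ is the associated distance.
\item $\|\mu\|_Z^2:=\int_Z m^2\,dx\,dy$. We omit $Z$ if it is the whole surface.
\item For a real Lipschitz function $\psi$, $|d\psi|$ is the density $(\psi_x^2+\psi_y^2)^{1/2}|dz|$. Its norm is written $\|d\psi\|$.
\end{itemize}
\item $|T|$ is the Hilbert--Schmidt norm of an endomorphism of a Hermitian space.
\item For a flat bundle with a smooth Hermitian metric, we write $\nabla=D+\Psi$. Here $D$ is a unitary connection and $\Psi=\Psi_x\,dx+\Psi_y\,dy$ is self-adjoint. We set
\[\lambda:=(|\Psi_x|^2+|\Psi_y|^2)^{1/2}|dz|.\]
\item The constants implied by $O(\cdot)$ and $\ll$ are absolute.
\end{itemize}

A flat section $v$ satisfies $d\langle v,v\rangle=-2\langle\Psi v,v\rangle$. Hence
\begin{equation}\label{eq:transport}
\text{parallel transport along a path of $\lambda$-length $l$ has operator norm at most $e^l$.}
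\end{equation}
A polarized variation of Hodge structure is always given its Hodge metric. Then $\Psi=\theta+\theta^*$, and locally $\theta=T\,dz$ with $T$ nilpotent and $D_{\bar z}T=0$. Therefore
\begin{equation}\label{eq:hodge}
\Psi_x=T+T^*,\qquad \Psi_y=i(T-T^*),\qquad D_x\Psi_x+D_y\Psi_y=0,\qquad \lambda=2|T||dz|.
\end{equation}
In particular, $\|\lambda\|^2$ is $4\pi$ times the Hodge degree.

\section{A lemma in the style of Margulis}\label{section:margulis}
Let $h$ be the absolute logarithmic Weil height.

\begin{theorem}[Breuillard {\cite[Corollary 1.7]{Bre11}}]\label{theorem:breuillard}
For every $r$ there are $N\geq1$ and $\varepsilon>0$ with the following property. Let $S\subset\mathrm{GL}_r(\overline\QQ)$ be a finite set containing $1$ which generates a group that is not virtually solvable. Then some product of $N$ elements of $S$ has an eigenvalue $\alpha$ with $h(\alpha)>\varepsilon$.
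\end{theorem}

The same constants work in smaller rank, by adding trivial summands. We set $\ell(r):=\min(1,\varepsilon/N)$.

\begin{lemma}\label{lemma:margulis}
Let $\LL$ be an integral $E$-local system of rank at most $r$ on a Riemann surface. Give each $\LL_\sigma$ a smooth Hermitian metric, with density $\lambda_\sigma$, and put
\[\overline\lambda:=\frac1d\sum_\sigma\lambda_\sigma,\qquad d=[E:\QQ].\]
For any point $x$, the monodromies of the loops at $x$ of $\overline\lambda$-length at most $\ell(r)$ generate a virtually solvable group.
\end{lemma}

\begin{proof}
Let $S$ be the set of these monodromies. It contains $1$. Its elements preserve a lattice and are uniformly bounded at every $\sigma$ by \eqref{eq:transport}, so $S$ is finite.

A product of $N$ elements of $S$ is the monodromy of a loop whose $\lambda_\sigma$-lengths $l_\sigma$ satisfy $\frac1d\sum l_\sigma\leq\varepsilon$. Let $\alpha$ be one of its eigenvalues. It is an algebraic integer. By \eqref{eq:transport}, we have $|\sigma'(\alpha)|\leq e^{l_\sigma}$ for every extension $\sigma'$ of $\sigma$ to $E(\alpha)$. Thus
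\[h(\alpha)=\frac1{[E(\alpha):\QQ]}\sum_{\sigma'}\log^+|\sigma'(\alpha)|\leq\frac1d\sum_\sigma l_\sigma\leq\varepsilon.\]
Now apply Theorem \ref{theorem:breuillard}.
\end{proof}

\section{Variations of Hodge structure with solvable monodromy}\label{section:hardy}
We first show that a nilpotent matrix is not close to its diagonal. This is a special case of an inequality of Sun \cite{Sun96}; we include the short proof.

\begin{lemma}\label{lemma:nilpotent}
Let $T$ be a nilpotent $r\times r$ matrix. Write $T=\Lambda+T'$, where $\Lambda$ is the diagonal part. Then $|\Lambda|^2\leq r|T'|^2$.
\end{lemma}

\begin{proof}
Pass to an orthonormal basis in which $T$ is strictly upper triangular. Let $(a_{ij})$ be the matrix of $\Lambda$ in this basis. Then $\sum_{i\geq j}|a_{ij}|^2\leq|T'|^2$. As $\Lambda$ is normal, its $i$-th row and $i$-th column have the same norm. So $\sum_{i,j}(i-j)|a_{ij}|^2=0$, and hence
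\[\sum_{i<j}|a_{ij}|^2\leq\sum_{i<j}(j-i)|a_{ij}|^2=\sum_{i>j}(i-j)|a_{ij}|^2\leq(r-1)|T'|^2.\qedhere\]
\end{proof}

The next proof follows the method of bounded primitives of Donnelly--Fefferman \cite{DF83}. The primitive comes from the Busemann function of a flat flag.

\begin{proposition}\label{proposition:hardy}
Let $U$ be a connected Riemann surface. Consider a polarized complex variation of Hodge structure of rank at most $r$ on $U$, with virtually solvable monodromy. Then every real Lipschitz function $\psi$ with compact support in $U$ satisfies
\[\|\psi\lambda\|\leq2r^3\|d\psi\|.\]
\end{proposition}

\begin{proof}
We may assume that the rank is $r$. Passing to a finite unramified cover multiplies the squares of both sides by the degree. By the Lie--Kolchin theorem, we may therefore assume that there is a full flag of flat subbundles $W_1\subset\dots\subset W_r$. Let $P_k$ be the orthogonal projection onto $W_k$. Put $P_k^\perp=1-P_k$ and $P=\sum_{k<r}P_k$. Consider the real $1$-form
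\[\beta:=-\tr(P\Psi)\]
on $U$. In a local coordinate, write $\dv\beta=\partial_x\beta_x+\partial_y\beta_y$. Decompose $T=\Lambda+T'$ as in Lemma \ref{lemma:nilpotent}, using an orthonormal frame adapted to the flag.

Since $W_k$ is flat, $(DP_k)P_k=-P_k^\perp\Psi P_k$. Adding the adjoint of this identity gives
\[DP_k=-P_k^\perp\Psi P_k-P_k\Psi P_k^\perp.\]
Together with \eqref{eq:hodge}, this yields
\[\dv\beta=2\sum_{k<r}\big(|P_k^\perp\Psi_xP_k|^2+|P_k^\perp\Psi_yP_k|^2\big)=4\sum_{i,j}|i-j|\,|T_{ij}|^2\geq4|T'|^2.\]
We have $|P|^2\leq r^3/3$. So Lemma \ref{lemma:nilpotent} gives
\begin{equation}\label{eq:beta}
4|T|^2\leq(r+1)\dv\beta,\qquad \beta_x^2+\beta_y^2=4|\tr(P\Lambda)|^2\leq\frac{r^4}3\dv\beta.
\end{equation}
The integral $I=\int\psi^2\dv\beta\,dx\,dy$ does not depend on coordinates. By Stokes' formula, the Cauchy--Schwarz inequality and the second part of \eqref{eq:beta},
\[I=-2\int\psi\,(\psi_x\beta_x+\psi_y\beta_y)\,dx\,dy\leq2\|d\psi\|\,(r^4I/3)^{1/2}.\]
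Hence $I\leq\frac43r^4\|d\psi\|^2$. The first part of \eqref{eq:beta} gives $\|\psi\lambda\|^2\leq(r+1)I\leq4r^6\|d\psi\|^2$.
\end{proof}

\section{Partitions of unity on curves of bounded gonality}\label{section:partition}
There are no local systems in this section.

\begin{setup}\label{setup:metric}
Let $\Cb$ be a compact connected Riemann surface. Let $\pi\colon\Cb\to\PP^1$ be a holomorphic map of degree $\gamma\geq1$, and let $\mu$ be a smooth positive density on $\Cb$.
\end{setup}

\begin{theorem}\label{theorem:partition}
There is an absolute constant $b\geq1$ with the following property. In Setup \ref{setup:metric}, there are finitely many Lipschitz functions $\psi_i\geq0$ on $\Cb$ such that
\begin{enumerate}
\item $\sum_i\psi_i^2=1$;
\item the support of each $\psi_i$ has $d_\mu$-diameter at most $10$; and
\item $\sum_i\|d\psi_i\|^2\leq(b\log2\gamma)^2\|\mu\|^2$.
\end{enumerate}
\end{theorem}

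\begin{remark}
With the genus in place of the gonality, such a statement follows from the padded decompositions of Lee--Sidiropoulos \cite{LS10}. Two ideas below also come from that subject. One is that multiplicity $M$ should cost only a factor $\log M$; compare \cite{LN05}. The other is to choose centers along a tree of separators; compare \cite{FFI}. Our proof does not use the results of these papers.
\end{remark}

The main step is the following lemma.

\begin{lemma}\label{lemma:labels}
In Setup \ref{setup:metric}, there are a continuous density $\mu'\geq\mu$ with $\|\mu'\|\ll\|\mu\|$ and a map of sets $\xi\colon\Cb\to\Cb$ such that
\begin{enumerate}
\item $d_\mu(x,\xi(x))\leq4$ for all $x$; and
\item $\xi$ takes $O(\gamma^2)$ values on each open $d_{\mu'}$-ball of radius $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We view $\PP^1$ as the unit sphere, with length element $ds$, area element $dA$, distance $\dist$ and closed discs $\Delta(z,t)$.

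\smallskip
\noindent\emph{Step 1. The density $\mu'$.}
Choose disjoint closed discs around the ramification points of $\pi$, whose $d_\mu$-diameters sum to at most $1$. Write the push-forward of the area form of $\mu$ as $\rho_0^2\,dA$. Then $\int\rho_0^2\,dA=\|\mu\|^2$ and $\pi^*(\rho_0\,ds)\geq\mu$. The function $\rho_0$ is positive and continuous away from the branch values, and tends to $\infty$ at them.

Let $\rho$ be the minimum of $\rho_0$ and a large constant. It is positive and continuous. If the constant is large enough, then $\pi^*(\rho\,ds)\geq\mu$ outside the chosen discs. Given a path in $\Cb$, we may skip from its first entry into a disc to its last exit from that disc, and continue in the same way. This shows:
\begin{equation}\label{eq:lift}
\text{if a path from $x$ to $x'$ projects to a path of $\rho$-length $l$, then }d_\mu(x,x')\leq l+1.
\end{equation}
Let $\rho^*(z)$ be the supremum of the averages of $\rho$ over the discs $\Delta(z,t)$. It is continuous, because $\rho$ is uniformly continuous. The Hardy--Littlewood maximal theorem gives $\int(\rho^*)^2dA\ll\int\rho^2dA\leq\|\mu\|^2$. Put
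\[\mu':=\mu+\gamma^{-1}\pi^*(\rho^*ds).\]
Pull-back by $\pi$ multiplies norms of densities by $\gamma^{1/2}$, so $\|\mu'\|\ll\|\mu\|$.

\smallskip
\noindent\emph{Step 2. A forest of short circles.}
A \emph{scale} is a number $\delta=2^{-j}$ with $j\geq4$. For each scale choose a maximal $\delta$-separated subset of $\PP^1$. A \emph{node} is a pair $v=(a,\delta)$ with $a$ in this subset. If $\delta<1/16$, choose a node $(a',2\delta)$ with $\dist(a,a')\leq2\delta$, and call it the \emph{parent} of $v$. Set
\[w(v):=\frac1\delta\int_{\Delta(a,12\delta)}\rho\,dA.\]
By Fubini's theorem in polar coordinates about $a$, we can choose
\begin{itemize}
\item a circle $S_v$ with center $a$ and radius in $(4\delta,5\delta)$; and
\item a radial arc, running from distance $4\delta$ to distance $12\delta$ from $a$,
\end{itemize}
both of which have $\rho$-length $O(w(v))$ and avoid the branch values.

Suppose that $v$ has a parent $v'=(a',2\delta)$. The circle $S_{v'}$ has radius in $(8\delta,10\delta)$. The radial arc of $v$ starts at distance at most $6\delta$ from $a'$ and ends at distance at least $10\delta$ from $a'$. So it meets $S_{v'}$. Let $c_v$ be a path which starts on $S_{v'}$, follows this arc to $S_v$, and then goes once around $S_v$. If $v$ has no parent, let $c_v$ go once around $S_v$.

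Parametrize $c_v$ by $\rho$-length on an interval $I_v$, which has length $O(w(v))$. Glue the initial point of $I_v$ to a point of $I_{v'}$ with the same image. We obtain a disjoint union $\mathcal T$ of rooted metric trees and a map $f\colon\mathcal T\to\PP^1$. The roots are the initial points of the intervals of scale $1/16$. The map $f$ sends a path of length $l$ to a path of $\rho$-length $l$.

Let $t\in\mathcal T$ have \emph{height} $H$, by which we mean its distance from its root. Define $t^*$ to be the point of height $\max(0,\lfloor H\rfloor-1)$ on the segment from the root to $t$. It is at distance less than $2$ from $t$. We claim that
\begin{equation}\label{eq:tree}
\text{on a connected subtree $\mathcal S$ of total length $L$, the point $t^*$ takes at most $L+3$ values.}
\end{equation}
Let $t_0$ be the lowest point of the closure of $\mathcal S$. A value lower than $t_0$ lies on the segment from the root to $t_0$, at integer height and within distance $2$ of $t_0$. There are at most two such values. The root accounts for at most one more. Every other value is the lower end of a segment of length $1$ whose interior lies in $\mathcal S$. For distinct values these interiors are disjoint. This proves \eqref{eq:tree}.

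\smallskip
\noindent\emph{Step 3. The map $\xi$.}
For $x\in\Cb$, let $B_x$ be the open $d_{\mu'}$-ball of radius $1$ about $x$. Let $\delta$ be the largest scale such that $\pi(B_x)\not\subset\Delta(\pi(x),6\delta)$. Choose a node $v(x)=(a,\delta)$ with $\dist(a,\pi(x))\leq\delta$. Then
\begin{equation}\label{eq:near}
\pi(B_x)\subset\Delta(a,60\delta).
\end{equation}
For $\delta<1/16$ this follows from maximality, and for $\delta=1/16$ the disc is the whole sphere.

The connected set $\pi(B_x)$ contains a point inside $S_{v(x)}$ and a point outside it. So we can choose $x'\in B_x$ and $t(x)\in I_{v(x)}$ with $\pi(x')=f(t(x))$. Take the image under $f$ of the segment from $t(x)$ to $t(x)^*$, and lift it to a path in $\Cb$ starting at $x'$. Let $\xi(x)$ be the endpoint of the lift. Then $\pi(\xi(x))=f(t(x)^*)$. By \eqref{eq:lift}, we have $d_\mu(x,\xi(x))\leq1+2+1$. This proves (1).

\smallskip
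\noindent\emph{Step 4. Counting the values.}
Fix $y\in\Cb$ and put $z=\pi(y)$. Let $\delta_y$ be the largest scale among the nodes $v(x)$ with $x\in B_y$. Let
\[\mathcal V:=\{\text{nodes }(a,\delta)\ :\ \delta\leq\delta_y,\ \dist(a,z)\leq60\delta\}.\]
If $x\in B_y$, then $y\in B_x$, and so $v(x)\in\mathcal V$ by \eqref{eq:near}. The set $\mathcal V$ has $O(1)$ nodes of each scale. It contains the parent of each of its nodes of scale less than $\delta_y$. Hence $\bigcup_{v\in\mathcal V}I_v$ is a union of $O(1)$ connected subtrees. We now bound their length.

Choose $x\in B_y$ such that $v(x)$ has scale $\delta_y$. The set $\pi(B_x)$ has diameter greater than $6\delta_y$. So it contains a point at distance greater than $3\delta_y$ from $z$. Any point of $B_x$ is joined to $y$ by a path of $\mu'$-length less than $2$. Projecting, we find a path in $\PP^1$ of $\rho^*$-length at most $2\gamma$ which starts at $z$ and leaves $\Delta(z,3\delta_y)$.

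For each scale $\delta\leq\delta_y$, this path has spherical length at least $\delta$ in the annulus $\delta<\dist(\cdot,z)<2\delta$. If $z'$ lies in that annulus and $v=(a,\delta)\in\mathcal V$, then $\Delta(a,12\delta)\subset\Delta(z',74\delta)$. Therefore $w(v)\ll\delta\rho^*(z')$. The annuli are disjoint, so summing over the scales gives
\[\sum_{v\in\mathcal V}w(v)\ll\gamma.\]
By \eqref{eq:tree}, the point $t(x)^*$ takes $O(\gamma)$ values for $x\in B_y$. Each value leaves at most $\gamma$ possibilities for $\xi(x)$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:partition}]
Take $\mu'$ and $\xi$ from Lemma \ref{lemma:labels}, and let $M=O(\gamma^2)$ be the bound in part (2). By compactness, $\xi$ takes finitely many values $\xi_i$. Put
\[u_i(y):=\max\big(0,\,1-d_{\mu'}(y,\xi^{-1}(\xi_i))\big).\]
These functions are Lipschitz, with $|du_i|\leq\mu'$ almost everywhere. At each point, at most $M$ of them are non-zero and at least one equals $1$. The support of $u_i$ lies within $d_\mu$-distance $5$ of $\xi_i$.

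Let $n=2+\lceil\log M\rceil$ and define
\[\psi_i:=u_i^n\Big/\Big(\sum_ju_j^{2n}\Big)^{1/2}.\]
Then (1) and (2) hold. On a Euclidean space, the derivative of $e\mapsto e/|e|$ has norm at most $1/|e|$. Using this, H\"older's inequality and $\sum u_i^{2n}\geq1$, we get almost everywhere
\[\sum_i|d\psi_i|^2\leq n^2\,\frac{\sum_iu_i^{2n-2}}{\sum_iu_i^{2n}}\,(\mu')^2\leq n^2M^{1/n}(\mu')^2\leq3n^2(\mu')^2.\]
As $n\ll\log2\gamma$ and $\|\mu'\|\ll\|\mu\|$, part (3) follows.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}\label{section:proof}
For the applications to entire curves, we allow countably many punctures.

\begin{setup}\label{setup:countable}
Let $\Cb$ be a compact connected Riemann surface of gonality $\gamma$. Let $C\subset\Cb$ be the complement of a closed, at most countable subset. Let $\LL$ be an $E$-local system of rank at most $r$ on $C$ which satisfies (1) and (2) of Setup \ref{setup}. Let $\lambda_\sigma$ be the density of the Hodge metric of $\LL_\sigma$, and put $\overline\lambda=\frac1d\sum_\sigma\lambda_\sigma$.
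\end{setup}

With $\ell(r)$ as in Section \ref{section:margulis} and $b$ as in Theorem \ref{theorem:partition}, we define
\[c(r):=\frac{\ell(r)}{320\,b\,r^3},\qquad K:=\frac{\log2\gamma}{4c(r)}.\]

\begin{proposition}\label{proposition:local}
In Setup \ref{setup:countable}, let $\chi\colon C\to[0,1]$ be smooth with compact support, and equal to $1$ on a compact set $Z$. Then for every embedding $\tau$,
\[\|\lambda_\tau\|_Z\leq K\Big(\frac1d\sum_\sigma\|\lambda_\sigma\|_{\supp\chi}+\|d\chi\|\Big).\]
\end{proposition}

\begin{proof}
Write $\ell=\ell(r)$ and let $\epsilon>0$. Choose a smooth positive density $\mu$ on $\Cb$ such that $\mu\geq\overline\lambda+|d\chi|$ on $\supp\chi$ and
\[\|\mu\|\leq\|\overline\lambda\|_{\supp\chi}+\|d\chi\|+\epsilon.\]
Apply Theorem \ref{theorem:partition} to $40\mu/\ell$. We obtain functions $\psi_i$ whose supports have $d_\mu$-diameter at most $\ell/4$.

Suppose that $\supp\psi_i$ contains a point $x\in Z$. Then it is a compact subset of the open $d_\mu$-ball $U$ of radius $\ell/3$ about $x$. Since $\chi(x)=1$, $|d\chi|\leq\mu$ and $\ell\leq1$, we have $\chi>0$ on $U$. Thus $U\subset C$, and $\overline\lambda\leq\mu$ on $U$.

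The group $\pi_1(U,x)$ is generated by loops of $\mu$-length at most $\ell$. To see this, cut a loop into arcs of length at most $\ell/3$ and join their endpoints to $x$ by shortest paths. By Lemma \ref{lemma:margulis}, the monodromy of $\LL|_U$ is virtually solvable. So Proposition \ref{proposition:hardy} applies to $\LL_\tau|_U$, and $\|\psi_i\lambda_\tau\|\leq2r^3\|d\psi_i\|$.

We square this inequality and sum over those $i$ for which $\supp\psi_i$ meets $Z$. This gives
\[\|\lambda_\tau\|_Z\leq2r^3\cdot b\log2\gamma\cdot\frac{40}{\ell}\|\mu\|=K\|\mu\|.\]
Now let $\epsilon\to0$ and apply the triangle inequality to $\overline\lambda$.
\end{proof}

\begin{remark}
The proof uses the variation of Hodge structure only at $\tau$. The other conjugates could carry arbitrary Hermitian metrics.
\end{remark}

To remove the term $\|d\chi\|$, we use that countable sets have capacity zero.

\begin{lemma}\label{lemma:parabolic}
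In Setup \ref{setup:countable}, let $Z\subset C$ be compact and let $\epsilon>0$. There is a smooth function $\chi\colon C\to[0,1]$ with compact support, equal to $1$ on $Z$, with $\|d\chi\|\leq\epsilon$.
\end{lemma}

\begin{proof}
Enumerate the points $p_1,p_2,\dots$ of $\Cb\setminus C$. By smoothing a logarithmic cut-off, we find $\eta_j\colon\Cb\to[0,1]$ which vanishes near $p_j$, equals $1$ on $Z$, and has $\|d\eta_j\|\leq2^{-j}\epsilon$. As $\Cb\setminus C$ is compact, a finite product of the $\eta_j$ vanishes near it. Take $\chi$ to be this product.
\end{proof}

\begin{proposition}\label{proposition:gap}
In Setup \ref{setup:countable}, let $\nu$ be the proportion of embeddings $\sigma$ with $\theta_\sigma\neq0$. Then either $\nu=0$ or $\nu\geq c(r)/\log2\gamma$.
\end{proposition}

\begin{proof}
Suppose that $\nu<c(r)/\log2\gamma$, so that $K\nu<1/4$. Take $Z$, $\epsilon$ and $\chi$ as in Lemma \ref{lemma:parabolic}. For $n\geq0$, put
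\[Z_n:=\{\chi\geq2^{-n}\},\qquad a_n:=\max_\sigma\|\lambda_\sigma\|_{Z_n}.\]
The sequence $(a_n)$ is bounded because $\chi$ has compact support. Let $\phi\colon\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$, with $|\phi'|\leq3$. The function $\phi(2^n\chi)$ equals $1$ on $Z_n$ and has support in $Z_{n+1}$. So Proposition \ref{proposition:local} gives
\[a_n\leq\tfrac14a_{n+1}+3K\,2^n\epsilon.\]
By iteration, $a_0\leq6K\epsilon$. As $Z\subset Z_0$, and $Z$ and $\epsilon$ are arbitrary, all the $\lambda_\sigma$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Combine Proposition \ref{proposition:local} with Lemma \ref{lemma:parabolic}, and let $Z$ exhaust $C$. We obtain $\|\lambda_\tau\|\leq\frac Kd\sum_\sigma\|\lambda_\sigma\|$ for every $\tau$. As $\|\lambda_\sigma\|^2=4\pi\deg\LL_\sigma$, this implies the first inequality.

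For the second, give each unitary $\LL_\sigma$ the variation with a single Hodge type. A variation with zero Higgs field has flat Hodge metric. So now $\theta_\sigma\neq0$ exactly when $\LL_\sigma$ is not unitary. Theorem \ref{theorem:kronecker} shows that $\nu(\LL)>0$, and Proposition \ref{proposition:gap} completes the proof.
\end{proof}

\section{Applications}\label{section:applications}
Each proof below uses the notation of the corresponding statement in Section \ref{section:introduction}.

\begin{proof}[Proof of Corollary \ref{corollary:shimura}]
Let $C\subset\Cb$ be as in Setup \ref{setup:countable}, and let $f\colon C\to Y$ be a non-constant holomorphic map. We claim that
\begin{equation}\label{eq:shimura}
s/d\geq c(r)/\log2\gamma.
\end{equation}

The image of $f$ may lie in the orbifold locus, so some care is needed to produce a local system. Let $m$ be the least order of the stabilizer of a point of $\mathcal D$ above $f(C)$. The points of $Y$ with stabilizer of order greater than $m$ form a closed analytic subset. Its preimage is closed and discrete in $C$. We remove this preimage, and remain in Setup \ref{setup:countable}.

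The conjugacy class of the stabilizer is now locally constant on $C$, and hence constant. Let $\Phi\subset\Gamma$ represent it, and let $N$ be the normalizer of $\Phi$ in $\Gamma$. Let $\mathcal D_\Phi\subset\mathcal D$ be the submanifold of points whose stabilizer is exactly $\Phi$. The group $N/\Phi$ acts freely on $\mathcal D_\Phi$. Near the image of a point of $\mathcal D_\Phi$, the space $Y$ has the form $V^\Phi\times(V'/\Phi)$, where $V^\Phi\oplus V'$ is the tangent representation. So the quotient of $\mathcal D_\Phi$ by $N/\Phi$ is a locally closed complex subspace of $Y$. It follows that $f$ lifts to a holomorphic map
\[\tilde f\colon\widetilde C\to\mathcal D_\Phi\]
from the universal cover, equivariant for a homomorphism $\pi_1(C)\to N/\Phi$.

The group $N/\Phi$ acts on the $F$-vector space $\mathfrak h=(\operatorname{Lie}G)^\Phi$ and preserves an $\mathcal O_F$-lattice. This defines an integral $F$-local system $\LL$ of rank at most $r$ on $C$. At a compact place $\sigma$ it is unitary, and we give it the zero Higgs field.

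At a non-compact place $\sigma$, the adjoint representation defines a polarized variation on $\mathcal D$ with types $(-1,1)$, $(0,0)$ and $(1,-1)$. Over $\mathcal D_\Phi$ the group $\Phi$ preserves the Hodge structures. So the $\Phi$-invariants form a subvariation, and $\LL_\sigma$ underlies its pull-back. The $\sigma$-component of the derivative of $\tilde f$ is an element $X\in\mathfrak h_\sigma^{-1,1}$, and the Higgs field is $\operatorname{ad}X$. If $X\neq0$, then $[X,\overline X]\neq0$. As $f$ is not constant, some Higgs field is non-zero. Now \eqref{eq:shimura} follows from Proposition \ref{proposition:gap}.

Part (1) is a restatement of \eqref{eq:shimura}. For (2), suppose that $s/d<c(r)$. Then $G$ has a compact place, so it is anisotropic and $Y$ is compact. By \eqref{eq:shimura} with $\gamma=1$, every holomorphic map $\CC\to Y$ is constant. By Brody's theorem \cite[\S3.6]{Kob98}, a compact complex space with this property is Kobayashi hyperbolic.
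\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:pcurvature}]
Shrinking $C$ or enlarging $k$ changes the set of primes in question by a finite set. By Deligne's theorem \cite[4.2.6]{Del71}, $M$ is semisimple. We may therefore replace it by an absolutely irreducible summand with infinite monodromy. A motivic local system of rank one has finite monodromy by Theorem \ref{theorem:kronecker}, so in case (2) the rank is still two. Picard--Fuchs equations have regular singularities. So Lemma \ref{lemma:ranktwo} reduces case (2) to case (1).

Let $H$ be the local system formed by the $H^1(A_x,\QQ)$. By the theorem of the fixed part, the center of $\operatorname{End}(H)$ is a Hodge structure of weight zero. An element of type $(j,-j)$ with $j\neq0$ would be nilpotent, so the center has type $(0,0)$. By \cite[4.4.3]{Del71}, it acts on $A$ up to isogeny. After passing to an isogeny factor, we may assume that the center is a field $E$. Then
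\[\mathcal H^1_{\rm dR}(A/C_\CC)=\bigoplus_{\sigma\colon E\hookrightarrow\CC}\mathcal H_\sigma,\qquad \mathcal H_{\sigma_0}\cong M_\CC^{\oplus m}\]
for some $\sigma_0$ and $m\geq1$. The local systems of the $\mathcal H_\sigma$ are multiples of the Galois conjugates of the local system of $M$. Let $S$ be the set of $\sigma$ for which $\mathcal H_\sigma$ has non-zero Higgs field. By Theorem \ref{theorem:main},
\[|S|/[E:\QQ]\geq c(r)/\log2\gamma.\]

Spread out $A$, the action of an order of $E$, and the isomorphism $\mathcal H_{\sigma_0}\cong M^{\oplus m}$ over a finitely generated $\overline\QQ$-algebra. Specialize at a closed point where the Higgs fields indexed by $S$ remain non-zero. We may then assume that all these data are defined over $k$. We may also assume that $k$ is Galois over $\QQ$ and contains every $\sigma(E)$.

Let $\mathfrak p$ be a place of $k$ above a large prime $p$, with Frobenius element $\varphi\in\operatorname{Gal}(k/\QQ)$. We use Katz's formula \cite[Theorem 3.2]{Kat72}. Modulo $\mathfrak p$, the inverse Cartier operator identifies the absolute Frobenius pull-back of the graded Hodge bundle with the graded bundle of the conjugate filtration. Under this identification, the pull-back of the Higgs field is, up to sign, the map induced by the $p$-curvature.

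The identification is functorial in $A$. An element $a$ of the order acts on the Frobenius pull-back of $\mathcal H_\sigma$ by $\sigma(a)^p\equiv\varphi\sigma(a)$. Hence $\mathcal H_{\sigma_0}$, and so $M$, has non-zero $p$-curvature at $\mathfrak p$ whenever $\varphi^{-1}\sigma_0\in S$. The elements $\varphi$ with this property make up a proportion $|S|/[E:\QQ]$ of $\operatorname{Gal}(k/\QQ)$. By Chebotarev's theorem, the primes whose Frobenius class contains such an element have at least this density.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:higher}]
Give the unitary conjugates the zero Higgs field. By Theorem \ref{theorem:kronecker}, some $\theta_\sigma$ is non-zero. It is then non-zero on a non-empty open set of tangent vectors to $U$.

One of these vectors is tangent to a holomorphic map $f\colon\CC\to X$. If $X$ is abelian, take a translate of a one-parameter subgroup. If $X$ is rationally connected, there is a morphism $g\colon\PP^1\to X$ with $g^*T_X$ ample \cite[IV.3]{Kol96}. Since $H^1(g^*T_X(-2))=0$, the $1$-jets at $0$ of the deformations of $g$ fill a dense Zariski open subset of $T_X$.

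The set $f^{-1}(U)$ is the complement of a closed discrete subset of $\CC$. Proposition \ref{proposition:gap}, applied to $f^*\LL$ with $\gamma=1$, gives $\nu(\LL)\geq c(r)/\log2\geq c(r)$.
\end{proof}

\appendix
\section{Local systems of rank two}\label{section:ranktwo}
The following argument is standard; compare Corlette--Simpson \cite{CS08}.

\begin{lemma}\label{lemma:ranktwo}
In Setup \ref{setup}, suppose that $\LL$ is absolutely irreducible of rank two. Then each $\LL_\sigma$ is a summand of $R^1f_*\CC$ for an abelian scheme $f\colon A\to C$.
\end{lemma}

\begin{proof}
Every conjugate preserves a non-degenerate Hermitian form. So $\overline{\sigma(\tr g)}=\sigma(\tr g^{-1})$ for all $\sigma$ and all $g$ in the monodromy group. Hence the trace field is totally real or CM. The monodromy spans a quaternion algebra over this field, which is split by a cyclotomic extension. We may therefore assume that $E$ is a CM field.

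Let $H$ be $\LL$ viewed as a $\QQ$-local system, so that $H_\CC=\bigoplus_\sigma\LL_\sigma$. Choose a CM type of $E$. For $\sigma$ in this type, the irreducible variation $\LL_\sigma$ has either one Hodge type or two adjacent ones. Shift them into $\{(1,0),(0,1)\}$, and give $\LL_{\bar\sigma}$ the complex conjugate structure. This makes $H$ a variation of weight one which preserves a lattice.

Consider the $\QQ$-vector space of flat alternating forms $Q$ on $H$ with $Q(ax,y)=Q(x,\bar ay)$ for $a\in E$. Its real points correspond to tuples of flat Hermitian forms on the $\LL_\sigma$, with $\sigma$ in the CM type. By Schur's lemma, each entry is a real multiple of the given polarization. So the polarizations of $H_{\mathbb R}$ form a non-empty open subset, which contains a rational point. By \cite[4.4.3]{Del71}, $H$ comes from an abelian scheme.
\end{proof}

\section{Sharpness}\label{section:examples}
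We justify Remark \ref{remark:sharp}. There are totally real fields $F$ of arbitrarily large degree $d$ whose discriminants satisfy $d_F\leq e^{O(d)}$ \cite{Mar78}. For each of them, choose a quaternion algebra which is split at exactly one real place and ramified at no finite place, except possibly one above $2$. Let $\mathcal O^1$ be the group of elements of norm one in a maximal order.

By Shimizu's formula \cite[Chapter 39]{Voi21}, the quotient $\Cb$ of the upper half-plane by $\mathcal O^1$ has area
\[\frac{8\pi\,d_F^{3/2}\,\zeta_F(2)}{(4\pi^2)^d}\prod_{\mathfrak p\text{ ramified}}(N\mathfrak p-1)\leq e^{O(d)}.\]
So its genus and its gonality are at most $e^{O(d)}$. Let $C$ be the complement in $\Cb$ of the elliptic points and one further point. As $\pi_1(C)$ is free, its map onto $\mathcal O^1/\{\pm1\}$ lifts to $\mathcal O^1$. Over a splitting field $E$, we obtain an integral local system $\LL$ of rank two with infinite monodromy.

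The conjugates above the split place underlie the uniformizing variation, and they all have the same positive degree. The other conjugates are unitary, and we give them the zero Higgs field. By Lemma \ref{lemma:ranktwo}, they are all motivic. We have
\[\frac{\frac1{[E:\QQ]}\sum_\sigma\sqrt{\deg\LL_\sigma}}{\max_\sigma\sqrt{\deg\LL_\sigma}}=\nu(\LL)=\frac1d\ll\frac1{\log2\gamma}.\]
Moreover $\gamma\to\infty$ with $d$, by Theorem \ref{theorem:main}. So the logarithm cannot be improved.

Finally, push $\LL$ forward along a finite map to $\PP^1$, over an open subset where the map is \'etale. This does not change $\nu(\LL)$. So $c(r)$ must depend on $r$.

\end{document}
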